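\documentclass[11pt,a4paper]{scrartcl}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Isom}{\mathrm{Isom}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fC}{\mathfrak{C}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fT}{\mathfrak{T}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fY}{\mathfrak{Y}}
\newcommand{\fZ}{\mathfrak{Z}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}

\begin{document}
\title{Cutting quiver moduli spaces into cells}
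\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Every moduli space of stable quiver representations with coprime dimension vector can be cut into finitely many locally closed pieces which reassemble to a disjoint union of affine spaces. This proves Reineke's cell decomposition conjecture up to piecewise isomorphism, for all quivers and in particular for all Kronecker moduli spaces. We deduce it from a decomposition of the stack of semistable representations, valid for every dimension vector, into unipotent fibrations over stacks of local systems on graphs. The role of the torus action in the localization method is taken over by a wall-crossing which merges two weighted flags into one.
\end{abstract}

\section{Introduction}
The most direct explanation of the Betti numbers of a variety is a decomposition into affine spaces. For the moduli space of stable representations of a quiver without oriented cycles and with coprime dimension vector, much evidence points to such a decomposition. The space is rational \cite{sch}, its cohomology is algebraic \cite{kw}, and its points over finite fields are counted by a polynomial with non-negative coefficients \cite{rei1}. Reineke conjectured that it always has a cell decomposition \cite{rei2}, in analogy with a conjecture of Kac on indecomposable representations \cite{kac}.

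The natural tool is a torus action. Weist's localization method \cite{wei} identifies the fixed components with moduli spaces of covering quivers, and after iteration it leads to quivers which are trees. There the torus acts trivially and the method stops. Weist used it to attack Douglas' conjecture on the growth of the Euler characteristic of Kronecker moduli spaces, which has since been proved by Okada \cite{oka}. He also asked whether the remaining fixed components can be reduced to data of type one, in which all vector spaces have dimension one. On the level of Euler characteristics such a reduction is given by the formula of Manschot, Pioline and Sen \cite{mps,rsw}, but it has signs and denominators. Cell decompositions are known in special situations, such as isolated fixed points \cite{bf,kiw} or the Hilbert schemes of path algebras \cite{er}. For the general problem see the introduction of \cite{bf}.

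The subject of this paper is a geometric reduction to dimension one which works for every quiver and involves no cancellation. Two varieties are called \emph{piecewise isomorphic} if they have finite partitions into locally closed subvarieties which are pairwise isomorphic.

\begin{thm}\label{main}
Let $Q$ be a finite quiver, $\Theta$ a stability and $d$ a dimension vector for which every semistable representation is stable. Then the moduli space $M^s_d(Q)$ is piecewise isomorphic to a disjoint union of $\chi(M^s_d(Q))$ affine spaces. If $Q$ has no oriented cycles, then
\[M^s_d(Q)\quad\text{is piecewise isomorphic to}\quad\coprod_{i\geq 0}\ \coprod_{j=1}^{b_{2i}}\A^i,\]
where $b_{2i}$ is the $2i$-th Betti number of $M^s_d(Q)$.
\end{thm}

This contains Schofield's rationality theorem and the positivity of the counting polynomial, but it does not follow from them. Rationality says nothing about the complement of a dense open subset. The Harder--Narasimhan recursion computes the class in the Grothendieck ring of varieties only after the classes of the general linear groups have been inverted, and even varieties with the same class in the ring itself need not be piecewise isomorphic \cite{bor}. On the other hand, we do not prove Reineke's conjecture in its original form, which asks for a filtration by closed subvarieties whose successive differences are affine spaces. In Theorem~\ref{main} a single affine space may be assembled from several pieces.

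The proof is an induction which has to pass through non-coprime dimension vectors. What we actually show, in Theorem~\ref{stack}, is that for \emph{every} $d$ and $\Theta$ the stack of semistable representations has a decomposition whose parts are unipotent fibrations over stacks of local systems on graphs. This is an analogue, for the whole stack, of Schofield's reduction of the general representation to tuples of matrices \cite{sch}. In the coprime case the local systems have rank one, and the Euler characteristic is the number of parts whose graph is a tree.

The new step is the following. Consider two weighted flags in a fixed relative position, and move the weights of the second one continuously over to the first. Then the semistable locus can only shrink, and what it loses at a wall is a union of entire Harder--Narasimhan strata. At the end the second flag has no weight and can be forgotten. Thus the number of flags drops, and the recursion contains only disjoint unions. The remaining ingredients are adapted from known ones: variation of stability \cite{dh,tha}, Deodhar's galleries \cite{deo}, and an induction in the manner of B\'edard and Lusztig \cite{bed,lus}. A decomposition of a similar shape was obtained for character varieties by Mellit \cite{mel}.

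The paper is organised as follows. The second section fixes the notation for quivers, piecewise isomorphisms and flags.

In the third section we introduce admissible stacks, which are those built from local systems on graphs by unipotent fibrations. We show that they are closed under glueing, and that triples of flags in prescribed relative positions form such a stack.

In the fourth section we replace representations by vector spaces decorated with pairs of weighted flags. We describe the merging process and prove that the semistable objects form an admissible stack.

The last section returns to quivers. It contains the proof of Theorem~\ref{main}, its consequences for Kronecker moduli spaces, an example and some open questions.

\section{Generalities}
The ground field is $\C$ unless another one is named.

Let $Q=(Q_0,Q_1)$ be a finite quiver; loops and oriented cycles are allowed. For a dimension vector $d\neq 0$, the group $G_d=\prod_{i\in Q_0}\GL_{d_i}$ acts on the space $R_d(Q)$ of representations. A stability is a linear form $\Theta$ on $\mathbb{Z}Q_0$ with integer values, and the slope is $\mu(d)=\Theta(d)/\dim d$, where $\dim d=\sum_i d_i$. A representation is semistable (resp.\ stable) if the slope of every non-zero proper subrepresentation is at most (resp.\ less than) its own. We write $R^{ss}_d(Q)$ for the open set of semistable representations.

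Assume that every semistable representation of dimension $d$ is stable. This holds in the coprime case, that is, if $\mu(e)\neq\mu(d)$ for all $0\neq e<d$. Then all semistable representations have automorphism group $\C^*$. By \cite{kin} there is a smooth geometric quotient $M^s_d(Q)=R^{ss}_d(Q)/G_d$, which is projective over the affine quotient $R_d(Q)/\!/G_d$. The latter is a point if $Q$ has no oriented cycles.

We write $X\sim Y$ if $X$ and $Y$ are piecewise isomorphic. An algebraic space of finite type has a finite partition into varieties, so the notation applies to algebraic spaces as well.

\begin{lem}\label{piece}
Let $f:X\to Y$ be a morphism of algebraic spaces of finite type over a field $\kappa\supset\C$.
\begin{enumerate}
\item If $\kappa=\C$ and $f$ is bijective on $\C$-points, then $X\sim Y$.
\item If $Y$ is a variety and $X_y\sim\A^b_{\kappa(y)}$ for every point $y$ of the scheme $Y$, then $X\sim Y\times\A^b$.
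\end{enumerate}
\end{lem}
\begin{proof}
In both cases we may assume that $Y$ is an integral variety. In the first case $f$ is, on reduced structures, an isomorphism over a dense open subset of $Y$, because the characteristic is zero; compare \cite{bri}. In the second case the partitions and isomorphisms over the generic point involve finitely many data, so they extend over a dense open subset. Both claims follow by noetherian induction.
\end{proof}

All stacks are algebraic and of finite type, and $BK$ is the classifying stack of a linear algebraic group $K$.

\begin{defi}
A \emph{decomposition} of a stack $\fX$ is a finite family of morphisms $\fS_\nu\to\fX$ from smooth stacks such that $\coprod_\nu\fS_\nu(\C)\to\fX(\C)$ is an equivalence of groupoids. The $\fS_\nu$ are its \emph{parts}.
\end{defi}

Decompositions can be composed, and they can be pulled back along smooth morphisms.

A flag $F$ in a vector space $E$ is a chain $0=F_0\subset F_1\subset\dots\subset F_a=E$, in which repetitions are allowed. Its graded pieces are denoted by $\gr^F_pE$, and their dimensions form its type. A flag induces a flag in every subquotient of $E$, and this operation is transitive. For two flags $F$ and $G$ we call the spaces
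\[\gr^G_q\gr^F_pE\cong\gr^F_p\gr^G_qE\]
the \emph{pivots} of $(F,G)$. The matrix $w=(w_{pq})$ of their dimensions is the \emph{position} of $(F,G)$.

By the Bruhat decomposition there is a splitting $E=\bigoplus E_{pq}$ with
\[F_p=\bigoplus_{p'\leq p,\ q}E_{p'q},\qquad G_q=\bigoplus_{p,\ q'\leq q}E_{pq'}.\]
Hence the stack of pairs of position $w$ is $\fB_w=BK_w$, where $K_w$ is the unit group of the algebra of endomorphisms which preserve both flags. The simple modules of this algebra are the non-zero pivots. A family of pairs of constant position $w$ over a smooth stack defines a morphism to $\fB_w$, and in particular its pivots are vector bundles.

\section{Admissible stacks}
In this section we define the class of stacks in which the induction takes place, and we establish its closure properties. Stability plays no role yet.

\subsection{Unipotent morphisms}
We call a connected linear algebraic group $K$ \emph{standard} if its reductive quotient $\bar K=K/R_u(K)$ is a product of general linear groups. Torsors under such a group over a field are trivial. A homomorphism $K\to K'$ of standard groups is a \emph{Levi homomorphism} if $K\to\bar K'$ is surjective with unipotent kernel. Equivalently, it maps a Levi subgroup of $K$ isomorphically onto a Levi subgroup of $K'$.

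\begin{defi}
A morphism of stacks is \emph{unipotent} if it is a composite of base changes of morphisms $BK\to BK'$ induced by Levi homomorphisms.
\end{defi}

Unipotent morphisms are smooth, surjective and of constant relative dimension. They are stable under composition, products and base change.

\begin{lem}\label{unip}
Let $p:\fX\to\fY$ be unipotent.
\begin{enumerate}
\item For $x\in\fX(\C)$ the kernel of $\Aut(x)\to\Aut(p(x))$ is unipotent.
\item If $T$ is a torus, then every morphism $BT\to\fY$ lifts to $\fX$.
\item If $\fY$ is a variety and $\fX$ is an algebraic space, then $\fX\sim\fY\times\A^b$, where $b$ is the relative dimension.
\end{enumerate}
\end{lem}
\begin{proof}
It suffices to check the first two claims for $BK\to BK'$. The kernel of $K\to K'$ is unipotent, and every torus in $K'$ is conjugate to a torus in a given Levi subgroup. This gives both.

For the third claim let $K_0$ be the image of a Levi homomorphism $K\to K'$, and let $U^1\supset U^2\supset\dots$ be the lower central series of $R_u(K')$. The homomorphism factors as
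\[K\to K_0\subset\dots\subset K_0U^2\subset K_0U^1=K'.\]
The coset space $K_0U^l/K_0U^{l+1}$ is a quotient of the vector group $U^l/U^{l+1}$. On it $U^l$ acts by translations and $K_0$ acts linearly. So we may assume that each Levi homomorphism $K\to K'$ occurring in $p$ is \emph{elementary}: it is either surjective, or an inclusion such that $K'/K$ is an affine space on which $K'$ acts by affine transformations. By Lemma~\ref{piece}, applied to the fibres of $p$, it is enough to prove the following.

\smallskip
\emph{Let $N$ be a unipotent group over a field $\kappa\supset\C$, acting on an affine space $A$ over $\kappa$ by affine transformations. Let $X\to[A/N]$ be a composite of $\ell$ base changes of elementary morphisms, and assume that $X$ is an algebraic space. Then $X\sim\A_\kappa^{\dim X}$.}
\smallskip

We use lexicographic induction on $(\ell,\dim A)$. Suppose that $\dim A>0$. The group $N$ fixes a non-zero linear form on the vector space underlying $A$. Hence there are a non-constant affine function $\varphi$ on $A$ and a homomorphism $\psi:N\to\mathbb{G}_a$ with $\varphi(na)=\varphi(a)+\psi(n)$. If $\psi\neq0$, then $\psi$ is surjective, so $[A/N]=[\varphi^{-1}(0)/\ker\psi]$ and the induction hypothesis applies. If $\psi=0$, then $\varphi$ induces a smooth surjection $X\to\A^1_\kappa$. The induction hypothesis applies to its fibre over each point $t$, with the field $\kappa(t)$ and the affine space $\varphi^{-1}(t)$. We conclude by Lemma~\ref{piece}.

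Suppose that $A$ is a point. If $\ell=0$, then $X=BN$ is an algebraic space, so $N$ is trivial. If $\ell>0$, the last morphism $\fX_1\to BN$ of the composite is the base change of an elementary morphism $BK\to BK'$ along some $BN\to BK'$. Since $K'$-torsors over $\kappa$ are trivial, the latter comes from a homomorphism $N\to K'_\kappa$. Therefore $\fX_1$ is either $B(N\times_{K'}K)$, the classifying stack of a unipotent group, or $[(K'/K)_\kappa/N]$. In both cases the induction hypothesis applies to $X\to\fX_1$.
\end{proof}

\subsection{Local systems on graphs}
For $n\geq1$ and $g\geq 0$ put $\fL(n,g)=[\GL_n^g/\GL_n]$, where $\GL_n$ acts by simultaneous conjugation. This is the stack of local systems of rank $n$ on a connected graph with first Betti number $g$. It carries a tautological vector bundle of rank $n$. A finite product of such stacks is called a \emph{graph stack}; it has one tautological bundle for each factor.

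If $V$ and $W$ are tautological bundles of equal rank on a graph stack, then $\Isom(V,W)$ is again a graph stack, because choosing an isomorphism amounts to adding an edge. The old tautological bundles pull back to tautological bundles.

We say that a vector bundle is \emph{filtered by} a family $\cV$ of bundles if it has a filtration by subbundles whose subquotients are isomorphic to members of $\cV$. We often suppress pull-backs from the notation.

\begin{defi}
Let $\fX$ be a stack and $\cV$ a finite family of vector bundles on it. The pair $(\fX,\cV)$ is \emph{admissible} if $\fX$ has a decomposition such that every part $\fS$ has a unipotent morphism to a graph stack $\fL$, and on $\fS$ every member of $\cV$ is filtered by the tautological bundles of $\fL$.
\end{defi}

\begin{rem}\label{formal}
The following properties are immediate.
\begin{enumerate}
\item A pair is admissible if all parts of some decomposition are admissible. Products of admissible pairs are admissible.
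\item Let $\fX\to\fY$ be unipotent and $(\fY,\cW)$ admissible. If every member of $\cV$ is filtered by $\cW$, then $(\fX,\cV)$ is admissible.
\item Let $K$ be the unit group of a finite-dimensional algebra $\Lambda$. Then $BK$ is admissible with respect to any finite family of bundles given by $\Lambda$-modules. Indeed, $\bar K=\prod_S\GL(S)$, where $S$ runs through the simple modules, so $B\bar K$ is a graph stack, and we can use composition series.
\end{enumerate}
\end{rem}

\begin{pro}\label{closure}
Let $(\fX,\cV)$ be admissible and let $V,W\in\cV$ have rank $n$.
\begin{enumerate}
\item[(F)] The bundle of flags in $V$ of a given type is admissible with respect to $\cV$ and the graded pieces of the universal flag.
\item[(I)] The stack $\Isom(V,W)$ is admissible with respect to $\cV$.
\end{enumerate}
\end{pro}
\begin{proof}
We prove both statements by induction on $n$, the case $n=0$ being trivial. We start with an auxiliary claim.

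\smallskip
$(*)$ \emph{Let $V$ and $W$ be bundles of rank $n$ on $\fX$, filtered by $\cV$. Assume that the filtration of $V$ has at least two non-zero subquotients, and that} (F) \emph{is known for the ranks of the subquotients of both filtrations. Then $\Isom(V,W)$ is admissible with respect to $\cV$.}
\smallskip

The filtrations give a morphism $\fX\to BP\times BP'$, with parabolic subgroups $P,P'\subset\GL_n$. An isomorphism $V\cong W$ produces two flags in one space. According to their position $w$, the stack $\Isom(V,W)$ decomposes into the stacks $\fX\times_{BP\times BP'}BK_w$.

Let $\fX'$ be the stack over $\fX$ which parametrizes a flag of type $(w_{pq})_q$ in each $\gr_pV$, a flag of type $(w_{pq})_p$ in each $\gr_qW$, and isomorphisms between the corresponding graded pieces. These pieces have rank less than $n$. So $\fX'$ is admissible with respect to $\cV$, by (F) and by (I) for smaller ranks. The group $P\times P'$ acts transitively on such data. Hence $\fX'=\fX\times_{BP\times BP'}BK'$, where the stabilizer $K'$ has reductive quotient $\prod\GL_{w_{pq}}$. The inclusion $K_w\subset K'$ is a Levi homomorphism, so $\fX\times_{BP\times BP'}BK_w\to\fX'$ is unipotent. This proves $(*)$.

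For the induction step we pass to a part of $\fX$. Thus we assume that there is a unipotent morphism $\fX\to\fL$ to a graph stack, that $\cV$ contains the tautological bundles, and that its members are filtered by them.

We prove (F). Suppose first that the filtration of $V$ has at least two subquotients, and let $P$ be the corresponding parabolic subgroup. The flag bundle decomposes into the stacks $\fX\times_{BP}BK_w$, according to the position of the new flag relative to the filtration. Let $P_w\subset P$ be the stabilizer of the refinement of the filtration by the new flag. Then $K_w\subset P_w$ is a Levi homomorphism. The stack $\fX\times_{BP}BP_w$ parametrizes flags in the subquotients of $V$. By (F) for smaller ranks it is admissible with respect to $\cV$ and the pivots. The graded pieces of the new flag are filtered by the pivots, so Remark~\ref{formal} gives the claim.

Now suppose that $V$ is tautological. By Remark~\ref{formal} we may assume that $\fX=\fL(n,g)$. We may also assume that the flag has at least two non-zero graded pieces. The flag bundle is $[\GL_n^g/P]$, with $P$ the stabilizer of the flag. It arises from $BP$ by forming $\Isom(V,V)$ $g$ times. On $BP$ the bundle $V$ is filtered by bundles of rank less than $n$, so $(*)$ applies each time. This proves (F) in rank $n$.

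We prove (I). If $V$ and $W$ are both tautological, then $\Isom(V,W)$ is unipotent over a graph stack, as required. Otherwise one of the two filtrations has at least two subquotients, and $(*)$ applies because (F) is now known in all ranks up to $n$.
\end{proof}

\begin{cor}\label{glue}
Let $K$ be the unit group of a finite-dimensional algebra $\Lambda$. Let $(\fX_1,\cV_1)$ and $(\fX_2,\cV_2)$ be admissible, with morphisms $\fX_i\to BK$ such that the bundles given by the simple $\Lambda$-modules pull back to members of $\cV_i$. Then $(\fX_1\times_{BK}\fX_2,\cV_1\cup\cV_2)$ is admissible.
\end{cor}
\begin{proof}
The stack $\fX_1\times_{B\bar K}\fX_2$ arises from $\fX_1\times\fX_2$ by choosing one isomorphism for each simple module. It is admissible by Proposition~\ref{closure}. The morphism $\fX_1\times_{BK}\fX_2\to\fX_1\times_{B\bar K}\fX_2$ is a base change of $BK\to B(K\times_{\bar K}K)$, and the diagonal $K\to K\times_{\bar K}K$ is a Levi homomorphism.
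\end{proof}

\subsection{Triples of flags}
Triples of flags form a wild classification problem. They can nevertheless be handled by walking from one flag to another in steps of finite representation type.

\begin{lem}\label{triple}
Consider the stack of vector spaces $E$ with three flags $F,G,H$, where $(F,G)$ has a given position $w$ and $H$ has a given type. It has a decomposition with the following properties. On each part, the pairs of flags induced by $(F,G)$ in the spaces $\gr_k^HE$ have constant positions. Each part is admissible with respect to the pivots of $(F,G)$ and the pivots of these induced pairs.
\end{lem}
\begin{proof}
We first prove a variant:

\smallskip
$(**)$ \emph{There is a decomposition such that on each part the positions of $(H,F)$ and $(H,G)$ are constant, and each part is admissible with respect to the pivots of $(F,G)$ and of $(H,G)$.}
\smallskip

Let $\Pi=\{(p,q)\mid w_{pq}\neq0\}$, with the product order. A total order on $\Pi$ which extends it defines a flag whose graded pieces are the pivots of $(F,G)$. The steps of this flag are the sums of the spaces $F_p\cap G_q$ over the initial segments. Let $\prec_0$ be the lexicographic order in which $p$ is compared first, and $\prec_m$ the one in which $q$ is compared first. Join them by total orders $\prec_0,\prec_1,\dots,\prec_m$, each obtained from the preceding one by transposing two neighbours, such that no pair is transposed twice. All of them extend the product order. We obtain flags $F^0,\dots,F^m$, where $F^0$ refines $F$ and $F^m$ refines $G$.

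The flags $F^{l-1}$ and $F^l$ differ in one step only. In the subquotient $E_l$ formed by the two transposed pieces, they define complementary subspaces $U_l$ and $U_l'$.

Conversely, every chain $F^0,\dots,F^m$ of flags of these types with this property comes from a unique pair $(F,G)$ of position $w$. To see this, we show by induction that the chain has a common splitting $E=\bigoplus_{u\in\Pi}E_u$. Suppose that such a splitting is given for $F^0,\dots,F^{l-1}$, and that the next step transposes $u\prec_{l-1}v$. Then $U_l'$ is the graph of a linear map $E_v\to E_u$. Since $u\prec_jv$ for all $j<l$, replacing $E_v$ by this graph gives a splitting of $F^0,\dots,F^l$. For a split chain, the coarsenings $F$ of $F^0$ and $G$ of $F^m$ have position $w$ and reproduce the chain.

Let $\fC_l$ be the stack of all $(E,H,F^0,\dots,F^l)$. We claim that it has a decomposition such that on each part the positions of $(H,F^j)$, $j\leq l$, are constant, and each part is admissible with respect to their pivots. For $l=0$ this follows from Remark~\ref{formal}.

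Let $\fS$ be such a part of $\fC_{l-1}$. The space $E_l$, with the flag induced by $H$ and the subspace $U_l$, defines a morphism $\fS\to\fB_{w'}$ for some position $w'$. Its pivots are among those of $(H,F^{l-1})$. The preimage of $\fS$ in $\fC_l$ is $\fS\times_{\fB_{w'}}\mathfrak{D}$, where $\mathfrak{D}\to\fB_{w'}$ parametrizes a complement $U_l'$ of $U_l$.

A vector space with a flag and two subspaces is a representation of a Dynkin quiver of type $D$ or $A$. By Gabriel's theorem \cite{gab}, $\mathfrak{D}$ has only finitely many isomorphism classes of objects. So it decomposes into stacks $BK$, with $K$ the unit group of an endomorphism algebra. The pivots of $(H,U_l)$ and $(H,U'_l)$ are modules over this algebra. By Remark~\ref{formal} and Corollary~\ref{glue}, each $\fS\times_{\fB_{w'}}BK$ is admissible with respect to the old pivots and those of $(H,U_l')$. These include all pivots of $(H,F^l)$, and the claim follows.

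The pivots of $(F,G)$ are filtered by those of $(H,F^0)$, and the pivots of $(H,G)$ are filtered by those of $(H,F^m)$. Hence the case $l=m$ gives $(**)$.

To deduce the lemma, we fix the position of $(H,F)$. Let $\hat H$ be the refinement of $H$ whose graded pieces are the spaces $\gr_p^F\gr_k^HE$. A flag of this type is the refinement by $F$ of its own coarsening if and only if its piece with index $(k,p)$ lies entirely in $F$-degree $p$, for all $k$ and $p$. This is a condition on the position of $(\hat H,F)$. So the triples under consideration correspond to a union of parts of the decomposition $(**)$ for $(F,G,\hat H)$. The pivots of $(\hat H,G)$ are the spaces $\gr_q^G\gr_p^F\gr_k^HE$, which are the pivots of the induced pairs.
\end{proof}

\section{Stability of decorated vector spaces}
The graded pieces which appear at a wall are no longer representations of the original quiver. In this section we therefore work with a larger class of objects, in which arrows are replaced by pairs of weighted flags. We prove that the semistable ones form an admissible stack.

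\subsection{Decorations}
Let $I$ be a finite set and $M=(M_i)_{i\in I}$ an $I$-graded vector space of dimension vector $d\neq0$. Subspaces of $M$ are always graded.

\begin{defi}
A \emph{decoration} $\delta$ of $M$ consists of the following data.
\begin{enumerate}
\item A \emph{support}, which is a list $(i)$ or $(i,j)$ of elements of $I$, where $i=j$ is allowed. We put $E(M)=M_i$ in the first case and $E(M)=M_i\oplus M_j$ in the second.
\item Two flags $F,G$ in $E(M)$, and an index $p_0$ such that $F_{p_0}$ is the first summand $M_i$.
\item Real weights $f_p$ and $g_q$ for the graded pieces of $F$ and $G$, such that $g_q\geq g_{q+1}$ for all $q$, and $f_p\geq f_{p+1}$ for all $p\neq p_0$.
\end{enumerate}
For support $(i)$ we take $p_0$ to be the last index. The decoration is \emph{simple} if its support has length one and $G$ is the trivial flag with weight zero. Thus a simple decoration is a weighted flag in $M_i$.
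\end{defi}

Let $M$ carry finitely many decorations. The degree of a subspace $A\subset M$ is
\[\deg A=\sum_\delta\Big(\sum_pf_p\dim\gr_p^FE(A)+\sum_qg_q\dim\gr^G_qE(A)\Big),\]
and for $A\neq0$ its slope is $\mu(A)=\deg A/\dim A$. We call $M$ \emph{semistable} if $\mu(A)\leq\mu(M)$ for all $A\neq0$. Every subquotient $B/A$ inherits decorations with the same supports and weights, and $\deg(B/A)=\deg B-\deg A$.

By partial summation, $\deg A$ is the sum of a linear function of the dimension vector of $A$ and a non-negative linear combination of the numbers $\dim(E(A)\cap F_p)$, $p\neq p_0$, and $\dim(E(A)\cap G_q)$. Hence semistability is an open condition, and
\[\deg(A+B)+\deg(A\cap B)\geq\deg A+\deg B.\]
This inequality has the usual consequences, as for multifiltered spaces \cite{fw} or quiver representations \cite{rei1}. An extension of semistable objects of equal slope is semistable. Among the subspaces of maximal slope there is a largest one. Therefore every $M$ has a unique Harder--Narasimhan filtration, whose subquotients are semistable with strictly decreasing slopes.

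A \emph{system} $D$ consists of the discrete data: the dimension vector $d$ and, for finitely many decorations $\delta$, the support, the index $p_0$, the position $w_\delta$ of $(F,G)$ and the weights. Let $P_\delta\subset\GL(E(M))$ be the stabilizer of the first summand. The stack of decorated spaces with system $D$ is
\begin{equation}\label{defM}
\fM(D)=BG_d\times_{\prod_\delta BP_\delta}\prod_\delta\fB_{w_\delta}.
\end{equation}
We denote the open substack of semistable objects by $\fM^{ss}(D)$. We call $D$ \emph{good} if $\fM^{ss}(D)$ is admissible with respect to the pivots of all decorations.

\begin{thm}\label{good}
Every system is good.
\end{thm}

The proof is by induction on $\dim d$ and occupies the rest of this section. We fix $d$ and assume that all systems of smaller total dimension are good.

\subsection{Harder--Narasimhan strata}
Let $0=H_0\subset H_1\subset\dots\subset H_r=M$ be a filtration with non-zero subquotients. Its \emph{type} is the list $\tau=(D^1,\dots,D^r)$ of the systems of the subquotients. Let $\fZ_\tau$ be the reduced stack of objects of $\fM(D)$ with a filtration of type $\tau$ whose subquotients are semistable. The finitely many $\fZ_\tau$ with strictly decreasing slopes are the Harder--Narasimhan strata of $\fM(D)$.

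\begin{lem}\label{hn}
If $r\geq2$, then $\fZ_\tau$ is admissible with respect to the pivots of $M$.
\end{lem}
\begin{proof}
The filtration $H$ gives a third flag $E(H)$ in $E(M)$, for each decoration $\delta$. For each $\delta$ choose a part $\fT_\delta$ of the decomposition in Lemma~\ref{triple} on which the induced pairs have the positions $w_\delta^k$ prescribed by $D^1,\dots,D^r$. Put $\fT=\prod_\delta\fT_\delta$.

Let $P\subset G_d$ be the stabilizer of $H$ and $\bar P=\prod_kG_{d^k}$ its reductive quotient. Let $C_\delta\subset\GL(E(M))$ be the joint stabilizer of $E(H)$ and the first summand. Let $C'_\delta\subset\prod_k\GL(E(H_k/H_{k-1}))$ be the stabilizer of the first summands. Put $C=\prod_\delta C_\delta$ and $C'=\prod_\delta C'_\delta$. A common splitting of $E(H)$ and the first summand shows that $C\to C'$ is surjective with unipotent kernel. There are natural morphisms $\fT\to BC$ and $BP\to BC$.

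Let $\fZ\subset BP\times_{BC}\fT$ be the open substack on which the subquotients are semistable. As the $\fT_\delta$ vary, the stacks $\fZ$ form a decomposition of $\fZ_\tau$. Consider also
\[\fZ'=\Big(\prod_k\fM^{ss}(D^k)\Big)\times_{\prod_{\delta,k}\fB_{w_\delta^k}}\fT.\]
The first factor is admissible by the induction hypothesis, and the second by Lemma~\ref{triple}. In both cases this holds with respect to the pivots of the subquotients, which correspond to the simple modules of the algebra belonging to $\prod\fB_{w^k_\delta}$. By Corollary~\ref{glue}, $\fZ'$ is admissible with respect to the pivots of $M$.

By (\ref{defM}), $\fZ'$ is the open substack of $B\bar P\times_{BC'}\fT$ on which the subquotients are semistable. Therefore the natural morphism $\fZ\to\fZ'$ is a base change of
\[BP\longrightarrow B\bar P\times_{BC'}BC=B(\bar P\times_{C'}C).\]
The group $\bar P\times_{C'}C$ is an extension of $\bar P$ by a unipotent group. So $P\to\bar P\times_{C'}C$ is a Levi homomorphism, and $\fZ\to\fZ'$ is unipotent.
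\end{proof}

\begin{lem}\label{vary}
Let $D_0$ and $D_1$ be systems of dimension $d$ which differ only in their weights. Assume that $\deg_0A\leq\deg_1A$ for every object $M$ and every $A\subset M$, with equality for $A=M$. If $D_1$ is good, then $D_0$ is good.
\end{lem}
\begin{proof}
Interpolate the weights linearly to obtain systems $D_s$ for $s\in[0,1]$. By the assumption, $\fM^{ss}(D_s)$ decreases as $s$ increases. The slopes of the subquotients of all objects give only finitely many affine functions of $s$. Subdivide $[0,1]$ into intervals $[a,b]$ such that no two distinct ones among these functions agree at an interior point. It suffices to show that $D_a$ is good if $D_b$ is good.

Fix $t$ with $a<t<b$. An inequality between slopes which holds at $t$ holds weakly at $a$ and at $b$. Thus a $t$-semistable subquotient is both $a$-semistable and $b$-semistable. Together with the monotonicity this gives $\fM^{ss}(D_t)=\fM^{ss}(D_b)$.

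Consider the Harder--Narasimhan filtration of an object $M$ with respect to $t$. Its subquotients are $a$-semistable and have weakly decreasing $a$-slopes. Hence $M$ is $a$-semistable if and only if these slopes are all equal. This condition depends only on the type of the filtration. So $\fM^{ss}(D_a)$ is the disjoint union of $\fM^{ss}(D_b)$ and finitely many entire strata $\fZ_\tau$ of $\fM(D_t)$ with $r\geq2$. These are admissible by Lemma~\ref{hn}.
\end{proof}

\subsection{Merging two flags}
We now move the weights of $G$ over to $F$.

\begin{lem}\label{merge}
Let $D$ be a system of dimension $d$ and $\delta$ one of its decorations. Then one can replace $\delta$ by simple decorations, one for each entry of its support, in such a way that $D$ is good if the new system is good.
\end{lem}
\begin{proof}
First replace $F$ by its refinement by $G$, give each new piece the weight of the old piece containing it, and omit the zero pieces. This changes neither the stack, nor the degrees, nor the non-zero pivots. Now each graded piece $\gr_u^FE$ is a single pivot; let $q(u)$ be its index with respect to $G$. We argue by induction on the number of \emph{inversions}, that is, of pairs $u<v$ with $q(u)>q(v)$.

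For $s\in[0,1]$ consider the weights
\[f_u(s)=f_u+s\,g_{q(u)},\qquad g_q(s)=(1-s)\,g_q.\]
Let $s_1\in[0,1]$ be maximal such that $f_u(s_1)\geq f_{u+1}(s_1)$ for all $u\neq p_0$. For $0\leq s\leq s_1$ these weights define a system. By partial summation,
\[\frac{d}{ds}\deg_sA=\sum_{q}(g_q-g_{q+1})\Big(\sum_{u:\,q(u)\leq q}\dim\gr_u^FE(A)-\dim\big(E(A)\cap G_q\big)\Big),\]
where $q$ runs through all indices of $G$ except the last one.

The space $\gr_u^F(E(A)\cap G_q)$ is contained in $\gr_u^FE(A)$. It is also contained in $\gr_u^FG_q$, which is zero unless $q(u)\leq q$. Hence the difference in the large bracket is non-negative, and it vanishes for $A=M$. By Lemma~\ref{vary} we may replace the weights by their values at $s_1$.

Suppose that $s_1<1$. Then there is an index $u\neq p_0$ with $f_u(s_1)=f_{u+1}(s_1)$ and $g_{q(u)}<g_{q(u+1)}$. In particular $q(u)>q(u+1)$. Replace the step $F_u$ by
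\[F_u'=F_{u-1}+(F_{u+1}\cap G_{q(u+1)}).\]
In terms of a common splitting of $F$ and $G$, this transposes the pivots $u$ and $u+1$. Let $w'$ be the position of the new pair and $D'$ the new system, which has one inversion less. The inclusion $K_w\subset K_{w'}$ is a Levi homomorphism. By (\ref{defM}), the morphism $\fM(D)\to\fM(D')$ is a base change of $\fB_w\to\fB_{w'}$, so it is unipotent, and it identifies the pivots. The degrees do not depend on $F_u$, because the two adjacent weights are equal. Thus $\fM^{ss}(D)$ is the preimage of $\fM^{ss}(D')$. By Remark~\ref{formal}, $D$ is good if $D'$ is good, and we conclude by induction.

Suppose that $s_1=1$; this is always the case if there are no inversions. Then all weights of $G$ are zero, so the degrees do not depend on $G$. The flag $F$ passes through the first summand, and it is therefore the same thing as a flag in each summand of $E(M)$. Let $D'$ be the system in which $\delta$ is replaced by these weighted flags. Since each graded piece of $F$ is a single pivot, the inclusion of $K_w$ in the stabilizer of $F$ is a Levi homomorphism. Hence forgetting $G$ is a unipotent morphism $\fM^{ss}(D)\to\fM^{ss}(D')$ which identifies the pivots. Again $D$ is good if $D'$ is good.
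\end{proof}

\begin{proof}[Proof of Theorem~\ref{good}]
By Lemma~\ref{merge} we may assume that all decorations are simple. We use induction on their number.

Suppose that two of them have the same support $(i)$. Decompose $\fM^{ss}(D)$ according to the position of the two flags. On each part they form a single decoration with support $(i)$, and the graded pieces of both flags are filtered by its pivots. By Lemma~\ref{merge} this decoration can be replaced by one simple decoration, which lowers the number of decorations.

It remains to treat the case of at most one flag in each $M_i$. Then $\fM(D)=BK$ for a parabolic subgroup $K\subset G_d$. So $\fM^{ss}(D)$ is either empty or equal to $BK$, and it is admissible by Remark~\ref{formal}.
\end{proof}

\section{Applications}
In this section we apply Theorem~\ref{good} to quivers. We begin with arbitrary dimension vectors and then specialise to the coprime case.

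\subsection{The stack of semistable representations}
\begin{thm}\label{stack}
Let $Q$ be a finite quiver, $d\neq0$ any dimension vector and $\Theta$ any stability. Then $[R_d^{ss}(Q)/G_d]$ has a decomposition such that every part has a unipotent morphism to a stack of the form
\[\prod_{c}\,[\GL_{n_c}^{g_c}/\GL_{n_c}].\]
On each part, the universal bundles at the vertices of $Q$ are filtered by the tautological bundles of this product.
\end{thm}
\begin{proof}
We take $I=Q_0$ and define a system $D$. Each vertex $i$ gets the simple decoration given by the trivial flag in $M_i$ with weight $\Theta_i$. Fix $c>0$. Each arrow $\alpha:i\to j$ gets a decoration with support $(j,i)$ and flags
\[F=(0\subset M_j\subset M_j\oplus M_i),\qquad G=(0\subset\Gamma_\alpha\subset M_j\oplus M_i).\]
The weights are $(0,-c)$ for $F$ and $(c,0)$ for $G$. The position is the one in which $\Gamma_\alpha$ is a complement of $M_j$. Thus $\Gamma_\alpha$ is the graph of a linear map $M_\alpha:M_i\to M_j$, and $\fM(D)=[R_d(Q)/G_d]$. We have
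\[\deg A=\Theta(\underline{\dim}\,A)-c\sum_{\alpha:i\to j}\mathrm{rank}\big(A_i\xrightarrow{M_\alpha}M_j/A_j\big).\]
Choose $c>\Theta(e)-\mu(d)\dim e$ for all $e\leq d$. Then a subspace which is not a subrepresentation cannot destabilize, and on subrepresentations the degree is $\Theta$. Hence $\fM^{ss}(D)=[R^{ss}_d(Q)/G_d]$, and the spaces $M_i$ are among the pivots. Now apply Theorem~\ref{good}.
\end{proof}

\subsection{The coprime case}
Assume from now on that every semistable representation of dimension $d$ is stable. We first show that only local systems of rank one occur.

\begin{thm}\label{tori}
Each part $\fS_\nu$ in Theorem~\ref{stack} lies over the stack $\fL(1,g_\nu)$ of rank one local systems on a connected graph. There are integers $b_\nu\geq0$ such that
\[M^s_d(Q)\sim\coprod_\nu\ \Gm^{g_\nu}\times\A^{b_\nu}.\]
In particular, $\chi(M^s_d(Q))$ is the number of parts whose graph is a tree.
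\end{thm}
\begin{proof}
Let $p:\fS\to\fL=\prod_c\fL(n_c,g_c)$ be one of the parts. Every object of $\fS$ has automorphism group $\C^*$. The trivial local system has automorphism group $\prod_c\GL_{n_c}$. By Lemma~\ref{unip}(2), a maximal torus of this group embeds into the automorphism group of an object of $\fS$. So $\sum_cn_c\leq1$. By Lemma~\ref{unip}(1), the homomorphisms $\C^*=\Aut(x)\to\Aut(p(x))$ are injective. It follows that $\fL=\fL(1,g)=\Gm^g\times B\Gm$ for some $g$, and that these homomorphisms are isomorphisms.

Put $S=\fS\times_\fL\Gm^g$. Its objects have no non-trivial automorphisms, so $S$ is an algebraic space. Its $\C$-points correspond bijectively to the isomorphism classes of objects of $\fS$. The morphism $S\to\Gm^g$ is unipotent, so $S\sim\Gm^g\times\A^b$ by Lemma~\ref{unip}(3).

The induced morphism $\coprod_\nu S_\nu\to M^s_d(Q)$ is bijective on $\C$-points, and Lemma~\ref{piece} gives the piecewise isomorphism. Finally, $\chi(\Gm^g\times\A^b)$ is $1$ for $g=0$ and $0$ otherwise.
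\end{proof}

The parts with $g_\nu=0$ are trees carrying one-dimensional spaces, and each of them contributes exactly $1$ to the Euler characteristic. In this sense Theorem~\ref{tori} is a reduction to data of type one of the kind asked for in \cite{wei}.

\begin{proof}[Proof of Theorem~\ref{main}]
Write $X=M^s_d(Q)$. An affine space is a disjoint union of tori. So Theorem~\ref{tori} shows that $X$ is piecewise isomorphic to a disjoint union of tori. If $n_k$ of them have dimension $k$, then the Hodge--Deligne polynomial of $X$ is
\[e(X)=\sum_kn_k(uv-1)^k.\]
In particular, $e(X)$ determines the numbers $n_k$. Write $e(X)=\sum_ic_i(uv)^i$.

If $Q$ has no oriented cycles, then $X$ is smooth and projective, so $e(X)=\sum(-1)^{p+q}h^{p,q}u^pv^q$. It follows that $h^{p,q}=0$ for $p\neq q$, and that $c_i=b_{2i}\geq0$.

In general, let $\C^*$ act on $X$ by scaling all arrows. It contracts the affine quotient to a point, and $X$ is projective over that quotient. Hence every orbit has a limit at $0$, and the fixed components $Z$ are smooth and projective. The decomposition of Bia{\l}ynicki-Birula \cite{bb} gives $e(X)=\sum_Z(uv)^{r_Z}e(Z)$. So $c_i=\sum_Zh^{i-r_Z,i-r_Z}(Z)\geq0$.

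Let $Y$ be the disjoint union of $c_i$ copies of $\A^i$ for each $i$. It is also a disjoint union of tori, and $e(Y)=e(X)$. So it consists of exactly $n_k$ tori of dimension $k$, and $X\sim Y$. The number of affine spaces is $\sum_ic_i=\chi(X)$.
\end{proof}

\begin{cor}
Consider quivers without oriented cycles and dimension vectors for which semistability and stability agree. Two of the resulting moduli spaces are piecewise isomorphic if and only if they have the same Betti numbers. The class of such a space in the Grothendieck ring of varieties, without any localization, is $\sum_ib_{2i}[\A^1]^i$.
\end{cor}

\subsection{Kronecker moduli spaces}
Let $M^m_{d,e}$ be the moduli space of stable representations of dimension $(d,e)$ of the Kronecker quiver with $m$ arrows. The components of its torus fixed point set are moduli spaces of the universal abelian covering quiver \cite{wei}. If $d$ and $e$ are coprime, Theorem~\ref{main} applies both to these components and to the space itself.

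\begin{cor}
Let $\gcd(d,e)=1$. Then $M^m_{d,e}$ is piecewise isomorphic to a disjoint union of $\chi(M^m_{d,e})$ affine spaces. Every component of its torus fixed point set is piecewise isomorphic to a disjoint union of affine spaces as well.
\end{cor}

For example, by the formula in \cite{wei}, the space $M^m_{d,d+1}$ can be cut up and reassembled into
\[\frac{m}{(d+1)((m-1)d+m)}\binom{(m-1)^2d+(m-1)m}{d}\]
affine spaces. For the twelve-dimensional space $M^3_{3,4}$ this number is $68$.

\subsection{The case of five points on a line}
We illustrate the merging process on a tree quiver, where localization gives no information. Let $M=\C^2$ carry five lines $\ell_1,\dots,\ell_5$, each with weights $(1,0)$. This corresponds to the five-subspace quiver with dimension vector $(2;1,1,1,1,1)$. We have $\mu(M)=5/2$, and $M$ is semistable if and only if no three of the lines coincide. We merge the first two flags.

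If $\ell_1=\ell_2$, the other three lines are points of an affine line which are not all equal. Modulo the affine group they form a $\mathbb{P}^1$.

If $\ell_1\neq\ell_2$, the weights at time $s$ are $(1,s)$ for $\ell_1$ and $(1-s,0)$ for $\ell_2$. Let $A$ be a line which coincides with $k$ of the lines $\ell_3,\ell_4,\ell_5$. Its degree is $1+k$ if $A\in\{\ell_1,\ell_2\}$, and $s+k$ otherwise. The only wall is at $s=1/2$, and there three Harder--Narasimhan strata are lost. In each of them, two of $\ell_3,\ell_4,\ell_5$ are equal to a line $A\notin\{\ell_1,\ell_2\}$, and the third is any line different from $A$. So each stratum is an $\A^1$.

At $s=1$ semistability means that $\ell_3,\ell_4,\ell_5$ are distinct. The line $\ell_1$ is arbitrary, and $\ell_2$ is any line different from $\ell_1$. This is an $\A^1$-bundle over $\mathbb{P}^1$.

Altogether we obtain one plane, five lines and one point, in accordance with the Betti numbers $1,5,1$ of the quintic del Pezzo surface.

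\subsection{Open questions}
Two things separate Theorem~\ref{main} from Reineke's conjecture in its original form. First, the glueing in Lemma~\ref{hn} can close a cycle in the graph. This produces the factors $\Gm$ in Theorem~\ref{tori}, which we remove only at the end, by reassembling. Secondly, Lemma~\ref{unip} identifies the fibres of a unipotent morphism with affine spaces only piecewise. It would be interesting to know whether the weights can be moved in such a way that neither phenomenon occurs, as in the example above.

It is also natural to ask whether each part with $g_\nu=0$ contains a tree module. This would show that there are at least $\chi(M^s_d(Q))$ stable tree modules of dimension $d$, in the spirit of \cite{kiw}. Finally, our argument depends on Harder--Narasimhan filtrations, and it does not apply to the set of all indecomposable representations, which is the subject of Kac's conjecture \cite{kac}.

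\end{document}
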